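\documentclass[reqno]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb, eucal, indentfirst}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title{The Bollob\'as--Thomason conjecture on judicious partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
A conjecture of Bollob\'as and Thomason asserts that every $r$-uniform hypergraph with $m$ edges has a vertex partition into $r$ parts, each meeting at least $\frac{r}{2r-1}m$ edges. We prove this conjecture for all $r$ and $m$, and show that, apart from isolated vertices, the extremal hypergraphs are exactly the regular ones on $2r-1$ vertices. More generally, for $2\le k\le r$ we find a partition into $k$ parts, each meeting at least $\frac{r}{r+k-1}m$ edges.
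\end{abstract}

\section{Introduction}
In a maximum cut of a graph with $m$ edges, each side meets at least $\frac{2m}{3}$ edges, and no bipartition of a triangle does better. The corresponding question for $r$-uniform hypergraphs asks for the largest $c_r$ such that the vertices can always be divided into $r$ parts, each meeting at least $c_rm$ edges. Any division of $2r-1$ vertices into $r$ parts has a part with at most one vertex, so the complete hypergraph of that order gives $c_r\le\frac{r}{2r-1}$. Bollob\'as and Thomason (see \cite{BRT93}, \cite{BS00}) conjectured that equality holds.

The first general lower bound, $c_r\ge\frac13(1-\frac1e)$, is due to Bollob\'as, Reed and Thomason \cite{BRT93}; Bollob\'as and Scott \cite{BS00} raised it to $0.27$. Haslegrave settled the case $r=3$ \cite{Has12} and proved that $c_r\ge\frac{r}{3r-4}$ for $r\ge4$ \cite{Has14}. Very recently Lin and Zeng \cite{LZb} obtained $c_r\ge\frac{11-\sqrt{13}}{18}\approx0.41$, which is better when $r\ge8$. There is also an asymptotic version of the problem, in which repeated edges are forbidden and $m\to\infty$. For that version Spink and Tiba \cite{ST}, improving on Ma and Yu \cite{MY12}, found the optimal constant $\frac{19}{27}$ for $r=3$, and Lin and Zeng \cite{LZa} obtained the constant $\frac{37}{64}$ for $r=4$. The latter result gives the conjecture for sufficiently large simple $4$-uniform hypergraphs.

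We shall prove the conjecture in full: $c_r=\frac{r}{2r-1}$ for every $r\ge2$. This is a special case of Theorem \ref{main}, which says that if every edge has at least $k$ vertices then there is a partition into $k$ parts, each meeting at least $\sum_e\frac{|e|}{|e|+k-1}$ edges. (For $k=2$ this bound follows from a result in \cite{LZa}.) In Theorem \ref{extremal} we determine all the hypergraphs for which the conjectured bound is attained.

Whereas the proofs in \cite{BS00} and \cite{Has14} improve a partition by local changes, ours compares two random procedures. The first puts the vertices of one edge into different parts, and then fills the parts in turn from a random ordering of the other vertices. The second greedily builds a single set which meets too few edges. We show that if the first procedure cannot succeed from a given edge, then the set built by the second meets that edge with probability at least $\frac{r}{2r-1}$; by averaging, this cannot be true of every edge. Starting each part from one vertex, and then checking that the shares of the remainder needed by the parts add up to at most one, is a device also used in \cite{LZb}; similar shares appear in \cite{MY12} and \cite{ST}.

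Throughout, hypergraphs are finite and may have repeated edges, which are counted with multiplicity.

\section{Parts from a random ordering}
The lemmas in this section concern families of sets, and make no reference to a hypergraph. Let $X$ be a set of $n\ge0$ elements. An \emph{up-set} is a family $\F$ of subsets of $X$, possibly empty, which is closed under taking supersets. For $N\subseteq X$ we write $\M(N)$ for the up-set of all subsets which meet $N$.

Give the elements $x\in X$ independent \emph{arrival times} $\tau_x$, uniform on $(0,1)$; we ignore the null event that two of these coincide. Let $X_t=\{x:\tau_x\le t\}$. For an up-set $\F$, let $T(\F)$ be the least $t\in[0,1]$ for which $X_t\in\F$, with $T(\F)=1$ if $\F$ is empty, and put
\begin{equation*}
a(\F)=\E\,T(\F).
\end{equation*}
Thus $a(\F)=0$ exactly when $\emptyset\in\F$, and $a(\F)=1$ exactly when $\F$ is empty.

Our first lemma shows that $a(\F)$ may be regarded as the share of $X$ which is needed to make a member of $\F$. The procedure in its proof is a form of the bag filling familiar from fair division.

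\begin{lemma}\label{fill}
If $\F_1,\ldots,\F_k$ are up-sets with $\sum_ia(\F_i)<1$, then there are pairwise disjoint sets $S_1,\ldots,S_k$ with $S_i\in\F_i$ for each $i$.
\end{lemma}
\begin{proof}
For a sequence $\sigma$ of distinct elements of $X$, write $|\sigma|$ for its length and $\sigma^*$ for its reverse. Let $L_i(\sigma)$ be the length of the shortest initial segment of $\sigma$ (possibly empty) whose elements form a member of $\F_i$, or $|\sigma|+1$ if there is no such segment.

Let $\pi$ list $X$ in order of arrival. Then $T(\F_i)$ is the $L_i(\pi)$th smallest arrival time, if we take the $0$th to be $0$ and the $(n+1)$th to be $1$. The ordering $\pi$ is uniformly distributed and independent of the sorted list of times, and the $j$th smallest time has mean $\frac{j}{n+1}$. Hence
\begin{equation}\label{length}
\E L_i(\pi^*)=\E L_i(\pi)=(n+1)a(\F_i).
\end{equation}

Starting with $\sigma_1=\pi$, carry out the following step for $i=1,\ldots,k$. If some initial segment of $\sigma_i$ forms a member of $\F_i$, take the shortest such segment as $S_i$ and delete it to leave $\sigma_{i+1}$. If not, the procedure fails and we stop. Let $Y_i=L_i(\sigma_i)$ if step $i$ is reached, and $Y_i=0$ otherwise. Whenever the procedure fails we have $\sum_iY_i=n+1$.

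Condition on step $i$ being reached, and on the sequence $\rho$ of elements deleted before it. The earlier steps examine nothing beyond $\rho$, so this amounts to conditioning on $\pi$ beginning with $\rho$. Consequently $\sigma_i$ is a uniformly random ordering of the remaining elements, and $L_i(\sigma_i)$ has the same conditional distribution as $L_i(\sigma_i^*)$. But $\sigma_i^*$ is an initial segment of $\pi^*$, so
\begin{equation*}
L_i(\sigma_i^*)=\min\left(L_i(\pi^*),|\sigma_i|+1\right)\le L_i(\pi^*).
\end{equation*}
Averaging over $\rho$ gives $\E Y_i\le\E L_i(\pi^*)$. By \eqref{length}, the probability of failure is therefore at most
\begin{equation*}
\frac{1}{n+1}\sum_i\E Y_i\le\sum_ia(\F_i)<1.\qedhere
\end{equation*}
\end{proof}

Next we need to control the distribution of $T(\F)$ in terms of its mean. The following two lemmas come from reliability theory. The first is a form of the closure theorem of Birnbaum, Esary and Marshall \cite{BEM66}. The second is the usual comparison with an exponential lifetime (see \cite{BP75}, and \cite{BlS79} for the case of equality). We include the standard arguments for both.

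\begin{lemma}[\cite{BEM66}; see also \cite{BP75}]\label{power}
Let $\D$ be an up-set, and let $g(p)$ be the probability that a random subset of $X$, containing each element independently with probability $p$, belongs to $\D$. Then $g(p^s)\le g(p)^s$ for all $p\in[0,1]$ and all real $s\ge1$.
\end{lemma}
\begin{proof}
We use induction on $n$; if $n=0$ then $g$ is identically $0$ or $1$. Otherwise fix $x\in X$, and let $g_0\le g_1$ be the corresponding probabilities, at $p$, for the up-sets $\{R:R\in\D\}$ and $\{R:R\cup\{x\}\in\D\}$ of subsets of $X\setminus\{x\}$. By the induction hypothesis,
\begin{equation*}
g(p^s)\le p^sg_1^s+(1-p^s)g_0^s=g_0^s+(pg_1)^s-(pg_0)^s.
\end{equation*}
The intervals $[pg_0,pg_1]$ and $[g_0,g(p)]$ both have length $p(g_1-g_0)$, and $pg_0\le g_0$. Since $y^s$ is a convex function of $y\ge0$, it follows that $(pg_1)^s-(pg_0)^s\le g(p)^s-g_0^s$, which gives the result.
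\end{proof}

\begin{lemma}\label{moment}
Let $\F$ be an up-set with $a=a(\F)\in(0,1)$, and put $b=\frac{a}{1-a}$. For every real $\lambda\ge1$,
\begin{equation*}
\E\left[(1-T(\F))^\lambda\right]\le\frac{1}{1+\lambda b}.
\end{equation*}
If equality holds for some $\lambda>1$, then $\F=\M(N)$ for a set $N$ of size $1/b$.
\end{lemma}
\begin{proof}
For $\lambda=1$ both sides equal $1-a$, so suppose $\lambda>1$. Write $T=T(\F)$ and $K=1/b$. The family $\D=\{R\subseteq X:X\setminus R\notin\F\}$ is an up-set which contains $X$ but not $\emptyset$. With $g$ as in Lemma \ref{power}, for $0<p<1$ we have $0<g(p)<1$ and
\begin{equation*}
g(p)=\Prob(X_{1-p}\notin\F)=\Prob(1-T<p).
\end{equation*}
In particular $\int_0^1g(p)\,dp=a=\frac{1}{K+1}$, so $h(p)=g(p)-p^K$ has integral zero over $[0,1]$.

Write $g(p)=p^{\kappa(p)}$. Lemma \ref{power} says that $\kappa(p^s)\ge\kappa(p)$ for $s\ge1$, so $\kappa$ is non-increasing on $(0,1)$. Hence there is some $p_0\in[0,1]$ such that $h\le0$ on $(0,p_0)$ and $h\ge0$ on $(p_0,1)$. Now
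\begin{align*}
\frac{1}{1+\lambda b}-\E\left[(1-T)^\lambda\right]
&=\int_0^1\lambda p^{\lambda-1}(1-p^K)\,dp-\int_0^1\lambda p^{\lambda-1}(1-g(p))\,dp\\
&=\lambda\int_0^1\left(p^{\lambda-1}-p_0^{\lambda-1}\right)h(p)\,dp,
\end{align*}
and the last integrand is non-negative. This proves the inequality.

If equality holds then, by continuity, $g(p)=p^K$ for all $p$. Let $N$ be a smallest member of $\D$. Then $p^{|N|}\le g(p)\le2^np^{|N|}$, and letting $p\to0$ shows that $|N|=K$. The supersets of $N$ already contribute $p^K$ to $g(p)$, so $\D$ has no other members. Thus $S\notin\F$ if and only if $S\cap N=\emptyset$.
\end{proof}

We now consider several up-sets at once. The same arrival times are used for all of them, so the variables $T(\F_i)$ need not be independent.

\begin{lemma}\label{product}
Let $2\le k\le r$ be integers, and let $\F_1,\ldots,\F_r$ be up-sets with $\sum_ia(\F_i)\ge\frac rk$. Then
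\begin{equation*}
\E\prod_{i=1}^r(1-T(\F_i))\le\frac{k-1}{r+k-1}.
\end{equation*}
If equality holds then $\F_1=\cdots=\F_r=\M(N)$ for a set $N$ of size $k-1$.
\end{lemma}
\begin{proof}
Write $T_i=T(\F_i)$ and $a_i=a(\F_i)$. If some $a_i=1$ then the product vanishes and the inequality is strict. Otherwise put $b_i=\frac{a_i}{1-a_i}$ and $b=\sum_ib_i$. The function $\frac{y}{1-y}$ is strictly increasing and strictly convex on $[0,1)$, and the mean of the $a_i$ is at least $\frac1k$. Therefore $b\ge\frac{r}{k-1}$, with equality only if every $a_i$ is $\frac1k$.

Let $I=\{i:b_i>0\}$; for $i\notin I$ we have $T_i=0$. For $i\in I$ set $\lambda_i=b/b_i\ge1$, so that $\sum_{i\in I}1/\lambda_i=1$. By H\"older's inequality and Lemma \ref{moment},
\begin{align*}
\E\prod_{i=1}^r(1-T_i)&\le\prod_{i\in I}\left(\E\left[(1-T_i)^{\lambda_i}\right]\right)^{1/\lambda_i}\\
&\le\prod_{i\in I}\left(\frac{1}{1+\lambda_ib_i}\right)^{1/\lambda_i}=\frac{1}{1+b}\le\frac{k-1}{r+k-1}.
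\end{align*}

Suppose that equality holds throughout. Then $b_i=\frac{1}{k-1}$ and $\lambda_i=r>1$ for every $i$, so Lemma \ref{moment} gives $\F_i=\M(N_i)$ with $|N_i|=k-1$. Equality in H\"older's inequality means that the variables $(1-T_i)^r$ are almost surely proportional. They have the same positive mean, so $T_1=\cdots=T_r$ almost surely. If there were an element $x\in N_i\setminus N_j$, we would have $T_i<T_j$ whenever $x$ arrived first. Hence the sets $N_i$ coincide.
\end{proof}

\section{The sharp bound}
Let $V$ be a finite set. Suppose that each subset of $V$ is called either \emph{good} or \emph{bad}, in such a way that the good sets form an up-set and the empty set is bad. We build a \emph{random greedy bad set} $B$ as follows. Give the vertices $v\in V$ independent arrival times $\tau_v$, uniform on $(0,1)$. Begin with the empty set, and accept each vertex into the set on its arrival unless this would make the set good. The final set $B$ is always bad.

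The next lemma shows that, when there are few disjoint good sets, $B$ is likely to meet any given set of sufficient size. Its second assertion is needed only for Theorem \ref{extremal}.

\begin{lemma}\label{greedy}
Let $k\ge2$, and suppose that there do not exist $k$ pairwise disjoint good sets. Then every $e\subseteq V$ with $|e|=r\ge k$ satisfies
\begin{equation*}
\Prob(B\cap e\ne\emptyset)\ge\frac{r}{r+k-1}.
\end{equation*}
If equality holds then $V\setminus e$ is the disjoint union of sets $N$ and $Z$, with $|N|=k-1$, such that
\begin{enumerate}
\item[(i)] $\{u,v\}$ is good whenever $u\in N$ and $v\in e$;
\item[(ii)] $Z\cup\{w\}$ is bad for every $w\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e=\{v_1,\ldots,v_r\}$ and $X=V\setminus e$. For each $i$ define the up-set
\begin{equation*}
\F_i=\{S\subseteq X:S\cup\{v_i\}\text{ is good}\},
\end{equation*}
and let $T_i=T(\F_i)$, using the same arrival times on $X$ as in the construction of $B$. Pairwise disjoint sets $S_i\in\F_i$ for $k$ different indices $i$ would give $k$ pairwise disjoint good sets $S_i\cup\{v_i\}$. By Lemma \ref{fill}, therefore, any $k$ of the numbers $a(\F_i)$ have sum at least $1$. Averaging over the choice of $k$ indices, we get $\sum_{i=1}^ra(\F_i)\ge\frac rk$.

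Let $A$ be the event that $\tau_{v_i}\ge T_i$ for every $i$. We claim that $A$ occurs whenever $B\cap e=\emptyset$. Indeed, in that case each $v_i$ was rejected, so the set of vertices accepted before it forms a good set together with $v_i$. This set contains no vertex of $e$, so it is a member of $\F_i$ contained in $X_{\tau_{v_i}}$, and hence $T_i\le\tau_{v_i}$.

The $T_i$ are determined by the arrival times on $X$, and $\tau_{v_1},\ldots,\tau_{v_r}$ are independent of those times and of each other. So, by Lemma \ref{product},
\begin{equation}\label{miss}
\Prob(B\cap e=\emptyset)\le\Prob(A)=\E\prod_{i=1}^r(1-T_i)\le\frac{k-1}{r+k-1},
\end{equation}
which is the desired bound.

Now suppose that both inequalities in \eqref{miss} are equalities. By Lemma \ref{product} there is a set $N\subseteq X$ of size $k-1$ with $\F_i=\M(N)$ for every $i$; let $Z=X\setminus N$. This gives (i). It also shows that $Z\cup\{v\}$ is bad for each $v\in e$, and hence that $Z$ is bad, so it only remains to prove (ii) for $w\in N$.

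Suppose that $w\in N$ and $Z\cup\{w\}$ is good. With positive probability the vertices of $Z$ arrive first, followed immediately by $w$ and then $v_1$. When this happens every $T_i$ equals $\tau_w$, so $A$ occurs. However, all of $Z$ is accepted, $w$ is rejected and $v_1$ is accepted, so $B$ meets $e$. The first inequality in \eqref{miss} is then strict, a contradiction.
\end{proof}

The main result follows by averaging over the edges. For a set $S$ of vertices of a hypergraph, $d(S)$ denotes the number of edges which meet $S$.

\begin{theorem}\label{main}
Let $k\ge2$, and let $G$ be a multi-hypergraph in which every edge has at least $k$ vertices. Then the vertices of $G$ can be partitioned into $k$ parts, each meeting at least
\begin{equation*}
\sum_{e\in E(G)}\frac{|e|}{|e|+k-1}
\end{equation*}
edges. In particular, for every $r\ge2$, every $r$-uniform multi-hypergraph with $m$ edges has a partition into $r$ parts, each meeting at least $\frac{r}{2r-1}m$ edges.
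\end{theorem}
\begin{proof}
Let $t$ be the displayed sum. We may assume that $G$ has an edge, so that $t>0$. Call a set $S$ of vertices good if $d(S)\ge t$. It is enough to find $k$ pairwise disjoint good sets, since any unused vertices can be added to one of them. If there are no such sets then, by Lemma \ref{greedy}, the random greedy bad set satisfies
\begin{equation*}
\E\,d(B)=\sum_{e\in E(G)}\Prob(B\cap e\ne\emptyset)\ge t.
\end{equation*}
This is impossible, because $d(B)<t$ for every outcome.
\end{proof}

By making the inequality in the definition of a good set strict, we can identify the extremal hypergraphs.

\begin{theorem}\label{extremal}
Let $r\ge2$, and let $G$ be an $r$-uniform multi-hypergraph with $m\ge1$ edges and no isolated vertices. Every partition of $G$ into $r$ parts has a part meeting at most $\frac{r}{2r-1}m$ edges if and only if $G$ is regular and has exactly $2r-1$ vertices.
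\end{theorem}
\begin{proof}
Put $t=\frac{r}{2r-1}m$. If $G$ is regular on $2r-1$ vertices then every degree is $t$, and every partition into $r$ parts has a part with at most one vertex.

Conversely, suppose that every partition into $r$ parts has a part meeting at most $t$ edges. Call $S$ good if $d(S)>t$; then there are no $r$ pairwise disjoint good sets. Since $d(B)\le t$ always, the bound of Lemma \ref{greedy}, with $k=r$, must hold with equality for every edge.

Fix an edge $e$, and take the corresponding sets $N$ and $Z$. Suppose there is a vertex $z\in Z$. It lies in some edge $e'$, and (i) applied to $e'$ gives a vertex $w$ such that $\{z,w\}$ is good. Then $Z\cup\{w\}$ is good, contrary to (ii) for $e$. Thus $Z$ is empty, and $G$ has $|e|+|N|=2r-1$ vertices. Moreover, (ii) now says that every degree is at most $t$. The degrees add up to $rm=(2r-1)t$, so they all equal $t$.
\end{proof}

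The condition on edge sizes in Theorem \ref{main} cannot be dropped, since a single edge with fewer than $k$ vertices misses some part of every partition into $k$ parts.

We have not determined the best constant in the asymptotic problem for simple hypergraphs, where for $r=3$ and $r=4$ the constants of \cite{ST} and \cite{LZa} exceed $\frac{r}{2r-1}$. However, Theorem \ref{main} and the following example show that this constant also tends to $\frac12$ as $r\to\infty$. Fix $4\le j\le r$, take disjoint sets $U$ and $W$ with $|U|=2r-j$ and $W$ arbitrarily large, and let the edges be all sets consisting of $r-1$ vertices of $U$ and one of $W$. Each vertex of $U$ misses a proportion $q=\frac{r-j+1}{2r-j}\le\frac12$ of the edges.

Suppose that each part of a partition $V_1,\ldots,V_r$ misses fewer than $q(1-\frac1j)m$ edges, and put $u_i=|V_i\cap U|$ and $p_i=|V_i\cap W|/|W|$. If $u_i=1$ then $V_i$ misses $q(1-p_i)m$ edges, so $p_i>\frac1j$. If $u_i=0$ then it misses $(1-p_i)m$ edges, so $p_i>\frac12\ge\frac2j$. Hence $p_i\ge\frac{2-u_i}{j}$ for every $i$, and at least one of these inequalities is strict because $|U|<2r$. But both sides sum to $1$, a contradiction. So some part always meets at most $(1-q(1-\frac1j))m$ edges, and for $j=\lceil\sqrt{2r}\,\rceil$ this is $(\frac12+O(r^{-1/2}))m$. It would be interesting to know whether $r^{-1/2}$ is the true order of the excess over $\frac12$ for large simple hypergraphs.

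\begin{thebibliography}{99}

\bibitem{BP75} R. E. Barlow and F. Proschan, \emph{Statistical Theory of Reliability and Life Testing: Probability Models}, Holt, Rinehart and Winston, 1975.

\bibitem{BEM66} Z. W. Birnbaum, J. D. Esary and A. W. Marshall, A stochastic characterization of wear-out for components and systems, \emph{Ann. Math. Statist.} \textbf{37} (1966), 816--825.

\bibitem{BlS79} H. W. Block and T. H. Savits, Systems with exponential life and IFRA component lives, \emph{Ann. Statist.} \textbf{7} (1979), 911--916.

\bibitem{BRT93} B. Bollob\'as, B. Reed and A. Thomason, An extremal function for the achromatic number, in \emph{Graph Structure Theory}, Contemp. Math. \textbf{147}, Amer. Math. Soc., 1993, 161--165.

\bibitem{BS00} B. Bollob\'as and A. D. Scott, Judicious partitions of 3-uniform hypergraphs, \emph{European J. Combin.} \textbf{21} (2000), 289--300.

\bibitem{Has12} J. Haslegrave, The Bollob\'as--Thomason conjecture for 3-uniform hypergraphs, \emph{Combinatorica} \textbf{32} (2012), 451--471.

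\bibitem{Has14} J. Haslegrave, Judicious partitions of uniform hypergraphs, \emph{Combinatorica} \textbf{34} (2014), 561--572; arXiv:1701.05855.

\bibitem{LZa} S. Lin and Q. Zeng, On several judicious partitioning problems of graphs and hypergraphs, arXiv:2610.19800 (2026).

\bibitem{LZb} S. Lin and Q. Zeng, Judicious $r$-partitions of $r$-uniform hypergraphs, arXiv:2611.13660 (2026).

\bibitem{MY12} J. Ma and X. Yu, Partitioning 3-uniform hypergraphs, \emph{J. Combin. Theory Ser. B} \textbf{102} (2012), 212--232.

\bibitem{ST} H. Spink and M. Tiba, Judiciously 3-partitioning 3-uniform hypergraphs, arXiv:1810.01731 (2018).

\end{thebibliography}

\end{document}
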